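\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dL}{\delta_{\mathrm L}}
\newcommand{\dT}{\delta_{\mathrm T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Cassels' product formula fails in dimension four, and\\
translative packings can beat lattices in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cassels asked whether the critical determinant of a Cartesian product of
symmetric convex bodies can be smaller than the product of their critical
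determinants. Gargava recently gave an example in dimension $8$. We give one in
dimension $4$, the least possible. It is a cylinder over a three-dimensional
polytope $K$. The same polytope has a packing by translates that is denser than
all of its lattice packings. Thus the theorem of L.~Fejes T\'oth and Rogers on
translative packings in the plane does not extend to space. Polytopes with both
properties exist in every dimension $n\ge3$. The proofs use no computer
calculation.
\end{abstract}

\section{Introduction}

Let $K\subset\R^n$ be a convex body that is symmetric, meaning $K=-K$. A lattice
is \emph{$K$-admissible} if it has no nonzero point in $\inte K$. The
\emph{critical determinant} $\Delta(K)$ is the least determinant of a
$K$-admissible lattice. Write $\dL(K)$ and $\dT(K)$ for the greatest densities
of lattice packings of $K$ and of arbitrary packings by translates of $K$. Then
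\begin{equation}\label{eq:density}
 \dL(K)=\frac{\vol(K/2)}{\Delta(K)}\le\dT(K).
\end{equation}

\subsection*{Previous results}

Products of admissible lattices show that
$\Delta(K\times L)\le\Delta(K)\Delta(L)$. Cassels \cite[pp.~227--228]{Cassels}
asked whether this inequality can be strict. Equivalently, as in Zong
\cite[Problem~1]{Zong05}, one asks whether the \emph{product formula}
\begin{equation}\label{eq:product}
 \dL(K\times L)=\dL(K)\,\dL(L)
\end{equation}
always holds. The classical case is that of a cylinder, $L=[-1,1]$. For
cylinders, \eqref{eq:product} was proved by Chalk and Rogers \cite{CR} and by
Yeh \cite{Yeh} when $K$ is planar, and by Woods \cite{Woods} when $K$ is the
three-dimensional ball. In 2026 Gargava \cite{Gargava} disproved
\eqref{eq:product} for two four-dimensional balls, using a rotated $E_8$
lattice. To my knowledge, $8$ was the least dimension of a known
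counterexample, and no pair $(K,L)$ violating \eqref{eq:product} with $L$ a
segment was known.

A related problem asks whether the inequality in \eqref{eq:density} can be
strict. L.~Fejes T\'oth \cite{FT} and Rogers \cite{Rogers} proved that
$\dT=\dL$ for all planar convex bodies. Non-convex planar counterexamples are
due to Bezdek--Kert\'esz and Heppes; see \cite[\S4]{BK}. For convex bodies the
problem is listed as open in $\R^3$ by Bezdek and Kuperberg \cite[\S4]{BK}, and
in every dimension $n\ge3$ by Zong \cite[Problem~1]{Zong14}. I know of no
earlier convex body, in any dimension, for which $\dT>\dL$ has been proved.

\subsection*{New results}

\begin{theorem}\label{thm:main}
For every $n\ge3$ there is a symmetric convex polytope $K\subset\R^n$ with the
following properties.
\begin{enumerate}
\item[(a)] $\Delta(K\times[-1,1])<\Delta(K)$. More generally,
$\Delta(K\times L)<\Delta(K)\Delta(L)$ whenever $L$ is a cube $[-1,1]^m$,
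$m\ge1$, or any symmetric planar convex body.
\item[(b)] $\dT(K)>\dL(K)$. In fact, a union of two translates of a lattice
gives a packing of $K$ that is denser than every lattice packing of $K$.
\end{enumerate}
\end{theorem}

Together with the planar theorems quoted above, and the trivial case of two
segments, this gives the exact dimension in which each statement first fails.

\begin{corollary}
The product formula \eqref{eq:product} holds for all symmetric convex bodies
with $\dim K+\dim L=N$ if and only if $N\le3$. It has a counterexample for every
pair of positive dimensions $(\dim K,\dim L)$ with a member at least $3$. The
equality $\dT=\dL$ holds for all convex bodies in $\R^n$ if and only if $n\le2$.
\end{corollary}

The only pair of dimensions for which \eqref{eq:product} remains undecided is
$(2,2)$. We do not improve the other results of \cite{Gargava}, which concern
the non-lattice analogues of \eqref{eq:product} and heights of flat tori.

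\section{The polytope}

Fix $n=k+2$ with $k\ge1$. We use coordinates $(x,y_1,\dots,y_k,z)$ on $\R^n$,
with standard basis $e_x,e_1,\dots,e_k,e_z$. The indices $i,j$ run over
$1,\dots,k$. All constants in $O(\cdot)$, and all thresholds implicit in the
word ``small'', depend only on $n$.

For small $\eps\ge0$ and $\sigma=\pm1$ put
\[
 q=2+8\eps,\qquad p_\sigma=1+\sigma\eps^2 .
\]
Define $K_\eps\subset\R^n$ by
\begin{align}
 |x|&\le2, \tag{K1}\label{K1}\\
 |x|+4|z|&\le5-4\eps, \tag{K2}\label{K2}\\
 k|y_i|+2|z|&\le k+2 &&(\text{all }i), \tag{K3}\label{K3}\\
 |p_\sigma x+16\sigma\eps z|+qk|y_i|&\le p_\sigma+16\eps^2+qk
   &&(\text{all }i,\ \sigma=\pm1), \tag{K4}\label{K4}\\
 |y_i|+|y_j|&\le2-\eps^4 &&(i<j). \tag{K5}\label{K5}
\end{align}
For $n=3$ condition \eqref{K5} is absent, and $K_\eps$ is cut out by $18$
half-spaces. Let
\[
 D=\{v\in\Z^n:\text{the coordinate sum of $v$ is even}\},\qquad \det D=2,
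\]
and write $x(v)$ for the first coordinate of $v$. We prove that $K=K_\eps$
satisfies Theorem~\ref{thm:main} for every sufficiently small $\eps>0$. This
rests on two propositions.

\begin{proposition}\label{prop:upper}
For small $\eps>0$ there are a linear map $B$ of $\R^n$ and a vector $h\in\R^n$
such that $\det B=1-\eps^6+O(\eps^7)$ and, for all $v\in D\setminus\{0\}$,
\begin{equation}\label{eq:avoid}
 Bv\notin\inte K_\eps\ \text{ if $x(v)$ is even},\qquad
 Bv\pm h\notin\inte K_\eps\ \text{ if $x(v)$ is odd}.
\end{equation}
\end{proposition}

\begin{proposition}\label{prop:lower}
For small $\eps>0$ we have $\Delta(K_\eps)\ge2-O(\eps^8)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main} from the propositions]
Fix $\eps>0$ so small that $K=K_\eps$ satisfies $0<2\det B<\Delta(K)$.

(b) The set
\[
 X=\{Bv: v\in D,\ x(v)\text{ even}\}\cup\{Bv+h: v\in D,\ x(v)\text{ odd}\}
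\]
is a union of two translates of a lattice. It has $1/(2\det B)$ points per unit
volume. By \eqref{eq:avoid}, no difference of two distinct points of $X$ lies in
$\inte K$. So $X+K/2$ is a packing, and its density is
$\vol(K/2)/(2\det B)>\dL(K)$ by \eqref{eq:density}.

(a) First let $L$ be a symmetric convex body of dimension $m\le2$. Take an
$L$-admissible lattice $M$ of determinant $\Delta(L)$ and a vector
$\ell_0\in\frac12M\setminus M$. The set $W=(M+\ell_0)\cap\inte L$ is symmetric
and does not contain $0$. Two distinct points of $W$ cannot be congruent modulo
$2M$, since half their difference would be a nonzero point of $M\cap\inte L$.
Hence $W$ consists of at most $2^{m-1}$ antipodal pairs.

Two such pairs cannot lie on one line through $0$. Indeed, such a line meets
$M+\ell_0$ in the odd multiples of a vector $\ell$ with $2\ell\in M$, and
$2\ell\notin\inte L$. As $m\le2$, there is therefore a linear functional $f$
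that takes only the values $\pm1$ on $W$. Put
\[
 \Lambda=\{(Bv+f(\ell)h,\ \ell): v\in D,\ \ell\in M+x(v)\ell_0\}.
\]
This is a lattice in $\R^{n+m}$ of determinant $2\det B\cdot\Delta(L)$. Consider
a nonzero point of $\Lambda$ with $\ell\in\inte L$. Either $x(v)$ is even,
$\ell=0$ and $v\neq0$, or $x(v)$ is odd and $f(\ell)=\pm1$. In both cases the
first component lies outside $\inte K$, by \eqref{eq:avoid}. Thus
\[
 \Delta(K\times L)\le2\det B\cdot\Delta(L)<\Delta(K)\Delta(L).
\]
Finally, $\Delta([-1,1]^m)=1$ for all $m$, so
$\Delta(K\times[-1,1]^m)\le\Delta(K\times[-1,1])<\Delta(K)$.
\end{proof}

\paragraph{The idea.}
This paragraph is motivation only. For $n=3$, the body $K_0/2$ is a truncated
octahedron that tiles space with the lattice $D$. In $K_\eps$, four facets have
been pushed inward and four others replaced by shallow roofs. The best lattices
are now the two shears of $D$ given by $z\mapsto z\pm\eps x$. They share the
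layer $x=0$, so their layers can be stacked alternately at no cost, just as the
hexagonal close packing arises from two face-centred cubic packings.

Each of the two lattices has a point of its second layer on the facet $x=2$.
The Lagrange multipliers of these two constraints are $1-\eps-p_{\pm1}/4$, and
they are \emph{different}. The alternating stacking needs only the average of
the two constraints. It can therefore relax the expensive one and pay with the
cheap one, which a lattice cannot do.

The multiplier identity \eqref{eq:trace} below is a form of Voronoi's eutaxy
condition. Lemma~\ref{lem:unique} uses the familiar belt argument from the
Venkov--McMullen theory of tilings \cite{McMullen}.

\section{The limiting tile}\label{sec:tile}

Give $\R^n$ the inner product $\ip{\cdot}{\cdot}$ with quadratic form
$x^2+2k\sum_iy_i^2+4z^2$. Volumes and determinants still refer to the standard
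coordinates. Let $V$ be the Voronoi cell of $D$ for this inner product. Then
$\vol V=2$ and
\[
 2V=\{g:\ip gv\le\ip vv\text{ for all }v\in D\}.
\]
A vector $v\in D$ lies in $2V$ exactly when it is a shortest vector of its class
$v+2D$. By Voronoi's criterion \cite[Chapter~21]{CS}, a nonzero $v\in D$ defines
a facet of $V$ exactly when $\pm v$ are the only shortest vectors of $v+2D$.

The nonzero classes of $D/2D$ are easy to list. One consists of vectors with all
coordinates even, and its shortest vectors are $\pm2e_x$. In any other class the
odd coordinates form a fixed nonempty set $J$ of even size. The shortest vectors
are then the vectors with entries $\pm1$ on $J$ and $0$ elsewhere, with a
prescribed product of signs. There are $2^{|J|-1}$ of them. So the set of facet
vectors is
\[
 R=\{\pm2e_x,\ \pm e_x\pm e_z,\ \pm e_z\pm e_i,\ \pm e_x\pm e_i,\
      \pm e_i\pm e_j\ (i<j)\},
\]
and \emph{no class has exactly four shortest vectors}.

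Expand the absolute values in \eqref{K1}--\eqref{K5} into linear inequalities.
At $\eps=0$ each of them is a positive multiple of $\ip gv\le\ip vv$ for one
$v\in R$. We say that the inequality \emph{belongs to} $v$. Two inequalities
belong to each vector $\pm e_x\pm e_i$, one for each $\sigma$, and one belongs
to each other vector of $R$. In particular $K_0=2V$. We also have
\begin{equation}\label{eq:strict}
 \ip v{v'}<\ip{v'}{v'}\qquad\text{for distinct }v,v'\in R,
\end{equation}
because $v-2v'$ is strictly longer than $v$.

\begin{lemma}\label{lem:ridge}
If the facets of $V$ with vectors $v_1,v_2$ meet in a ridge (a face of dimension
$n-2$), then $v_1-v_2\in R$.
\end{lemma}

\begin{proof}
Let $G$ be the ridge. The points of $D$ nearest to a relative interior point of
$G$ are the vertices of the Delaunay polygon dual to $G$. The edge vectors of
this polygon lie in $R$, two of its edges are $[0,v_1]$ and $[0,v_2]$, and it
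contains no lattice points other than its vertices. A lattice polygon with the
last property is a triangle or a parallelogram.

Suppose it is a parallelogram. Reflection in the point $(v_1+v_2)/2$ then
preserves $D$ and the polygon, and hence preserves $G$. So this point lies in
the relative interior of $G$ and has exactly four nearest lattice points. Thus
$v_1+v_2+2D$ has exactly four shortest vectors, which is impossible. The polygon
is therefore a triangle, with third edge $[v_1,v_2]$.
\end{proof}

\begin{lemma}\label{lem:unique}
The only $K_0$-admissible lattice of determinant at most $2$ is $D$.
\end{lemma}

\begin{proof}
Let $\Lambda$ be such a lattice. Then $V+\Lambda$ is a packing of density at
least $1$. So it is a tiling, and $\det\Lambda=2$.

Let $G$ be a ridge of $V$, with $v_1,v_2$ as in Lemma~\ref{lem:ridge}. The plane
$\Pi$ spanned by $v_1,v_2$ is the orthogonal complement of the direction of $G$.
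A planar lattice has only three nonzero classes modulo $2$. Hence $R\cap\Pi$
consists of exactly the six vectors
\[
 v_1,\quad v_2,\quad v_2-v_1,\quad -v_1,\quad -v_2,\quad v_1-v_2,
\]
listed in cyclic order. The three lines orthogonal to them cut $\Pi$ into six
sectors.

Call a relative interior point $g$ of $G$ \emph{generic} if every facet of a
tile that contains $g$ has a hyperplane containing $G$. Generic points are dense
in $G$. Near a generic point $g$, each tile containing $g$ is the product of the
affine hull of $G$ with a cone in $\Pi$. If $g$ is in the relative interior of a
facet of the tile, this cone consists of three sectors. Otherwise $g$ is in the
relative interior of a ridge of the tile. By Lemma~\ref{lem:ridge} the two facet
vectors at that ridge are consecutive in the list, so the cone consists of two
sectors. The tile $V$ occupies two sectors, and the remaining four can only be
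split as $2+2$. Hence \emph{no generic point lies in the relative interior of a
facet of any tile}.

Now let $F$ be the facet of $V$ with vector $v\in R$. The opposite facet is
$F-v$. For some $\lambda\in\Lambda$, the facet $F'=F-v+\lambda$ of $V+\lambda$
meets $F$ in a set of dimension $n-1$. Suppose $\lambda\ne v$. Then
$F'\not\subset F$, so the relative interior of $F'$ meets the relative boundary
of $F$ in a nonempty open subset of that boundary. This subset contains a
generic point of some ridge, a contradiction. Thus $R\subset\Lambda$. Since $R$
generates $D$ and $\det\Lambda=\det D$, we get $\Lambda=D$.
\end{proof}

\section{The dense packing: proof of Proposition~\ref{prop:upper}}

Put
\[
 \theta=\tfrac12\eps^3,\qquad r=8\eps^4,\qquad s=2\eps^3+8\eps^4,\qquad
 u=2\eps^6 .
\]
These numbers satisfy
\begin{equation}\label{eq:relations}
 r=16\eps\theta,\qquad \eps^2r=4u=(2q-16\eps)u,\qquad s=4\theta+r .
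\end{equation}
Define
\begin{gather*}
 Be_x=e_x-\theta e_z,\qquad Be_i=(1-2u/k)e_i,\qquad Be_z=se_x+(1+u)e_z,\\
 h=re_x+(\eps+u)e_z .
\end{gather*}
Then
\[
 \det B=(1-2u/k)^k(1+u+s\theta)=1-u+s\theta+O(\eps^{12})
       =1-\eps^6+O(\eps^7).
\]

We check \eqref{eq:avoid}. On $D\setminus K_0$, the norm with unit ball $K_0$ is
bounded below by a constant greater than $1$. As $\eps\to0$ we have $B\to I$,
$h\to0$ and $K_\eps\to K_0$. So for small $\eps$, \eqref{eq:avoid} holds for all
$v\in D\setminus K_0$ at once.

If $v$ has two nonzero coordinates $y_i,y_j$, then $Bv$ and $Bv\pm h$ satisfy
$|y_i|+|y_j|\ge2-4u/k>2-\eps^4$. They violate \eqref{K5}.

By the list of shortest vectors in Section~\ref{sec:tile}, only the following
$v$ remain, up to sign. Here $\sigma,\tau\in\{\pm1\}$ are arbitrary, and we use
\eqref{eq:relations}.
\begin{itemize}
\item $v=2e_x$. The point $Bv$ has $x=2$.

\item $v=e_z\pm e_i$. The point $Bv$ has $k|y_i|+2z=(k-2u)+2(1+u)=k+2$.

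\item $v=e_x\pm e_i$. The point $Bv+\sigma h$ has $x=1+\sigma r$,
$k|y_i|=k-2u$ and $z=-\theta+\sigma(\eps+u)$. Hence
\begin{align*}
 p_\sigma x+16\sigma\eps z+qk|y_i|
 &=p_\sigma+16\eps^2+qk+\sigma(r-16\eps\theta)+\eps^2r-(2q-16\eps)u\\
 &=p_\sigma+16\eps^2+qk .
\end{align*}

\item $v=e_x+\tau e_z$. The point $Bv+\sigma h$ has $x=1+\tau s+\sigma r$ and
$z=-\theta+\tau(1+u)+\sigma(\eps+u)$. Hence
\[
 x+4\tau z=5+(\sigma+\tau)r+4u+4\sigma\tau(\eps+u).
\]
This equals $5-4\eps$ if $\tau=-\sigma$, and $5+4\eps+O(\eps^4)$ if
$\tau=\sigma$.
\end{itemize}
In every case the point lies outside $\inte K_\eps$. \qed

\section{The bound for all lattices: proof of Proposition~\ref{prop:lower}}

Let $\Lambda$ be a $K_\eps$-admissible lattice. We may assume
$\det\Lambda\le2$.

\subsection*{Step 1. Reduction to lattices near $D$}

The bodies $K_\eps$ contain a fixed ball about $0$. By Mahler's compactness
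theorem \cite[Chapter~V]{Cassels}, any sequence of such lattices with $\eps\to0$
has a convergent subsequence. The limit is $K_0$-admissible and has determinant
at most $2$, so it is $D$ by Lemma~\ref{lem:unique}. Consequently we can write
$\Lambda=AD$, where the matrix $A$ tends to $I$ as $\eps\to0$, uniformly in
$\Lambda$.

Let $A_{\mu\nu}$ denote the $\mu$-coordinate of $Ae_\nu$. The reflection
$z\mapsto-z$ preserves $D$, and its only effect on \eqref{K1}--\eqref{K5} is to
interchange the numbers $p_1$ and $p_{-1}$. Conjugating $A$ by it if necessary,
we may assume $A_{zx}\ge0$. We write $p$ and $p'$ for the coefficients that now
occur in \eqref{K4} with $\sigma=1$ and $\sigma=-1$ respectively, so
$\{p,p'\}=\{1+\eps^2,1-\eps^2\}$.

Let $T$ be the shear $(x,y,z)\mapsto(x,y,z+\eps x)$, and write
\[
 A=T(I+\xi),\qquad t=\max_{\mu,\nu}|\xi_{\mu\nu}|,\qquad w=\xi_{zx}.
\]
Then $t\to0$ uniformly as $\eps\to0$, and $\det\Lambda=2\det(I+\xi)$. We must
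show that $\log\det(I+\xi)\ge-O(\eps^8)$. Set
\[
 \zeta=A_{zx}=\eps(1+\xi_{xx})+w\ge0,\qquad
 \zeta_i=A_{zi}=\xi_{zi}+\eps\xi_{xi}.
\]

\subsection*{Step 2. The constraints}

Let $v\in R$. By \eqref{eq:strict}, for small $\eps$ the point $Av$ strictly
satisfies every inequality that does not belong to $v$. Since
$Av\notin\inte K_\eps$, some inequality belonging to $v$ holds at $Av$ with
``$\ge$'' in place of ``$\le$''. For $v=2e_x$, $e_x-e_z$, $e_x+e_z$,
$e_z\pm e_i$ and $e_i\pm e_j$, in this order, we get
\begin{align}
 a&:=\xi_{xx}\ge0, \label{eq:a}\\
 b&:=(1-4\eps)(\xi_{xx}-\xi_{xz})+4(\xi_{zz}-w)\ge0, \label{eq:b}\\
 b'&:=8\eps+(1+4\eps)(\xi_{xx}+\xi_{xz})+4(\xi_{zz}+w)\ge0, \label{eq:bb}\\
 c_i^\pm&:=k(\xi_{ii}\pm\xi_{iz})+2(\xi_{zz}\pm\xi_{zi})
           +2\eps(\xi_{xz}\pm\xi_{xi})\ge0, \label{eq:c}\\
 &|\xi_{ij}+\xi_{ji}|\le\xi_{ii}+\xi_{jj}+\eps^4\qquad(i<j). \label{eq:ij}
\end{align}
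For $v=e_x\pm e_i$ there are two inequalities. For $\sigma=1$, the left side
minus the right side at $Av$ is
\[
 d_i^\pm:=(p+16\eps^2)(\xi_{xx}\pm\xi_{xi})+16\eps(w\pm\xi_{zi})
          +qk(\xi_{ii}\pm\xi_{ix}).
\]
For $\sigma=-1$ it is
$d_i^\pm+(p'-p)(\xi_{xx}\pm\xi_{xi})-32\eps(\zeta\pm\zeta_i)$. At least one of
these two numbers is nonnegative. With $[\alpha]_+=\max(\alpha,0)$, this says
\begin{equation}\label{eq:d}
 d_i^\pm+m_i^\pm\ge0,\qquad\text{where}\quad
 m_i^\pm:=\bigl[(p'-p)(\xi_{xx}\pm\xi_{xi})-32\eps(\zeta\pm\zeta_i)\bigr]_+ .
\end{equation}
Let $\bar c,\bar d,\bar m$ be the averages of $c_i^\pm,d_i^\pm,m_i^\pm$ over the
$2k$ choices of index and sign.

\subsection*{Step 3. The size of the terms $m_i^\pm$}

We claim that
\begin{equation}\label{eq:m}
 m_i^\pm=O(\eps t),\qquad
 \frac{\bar m}4\le3w^2+\frac3{2k}\sum_i\xi_{zi}^2+O(\eps t^2).
\end{equation}
Note that $|(p'-p)(\xi_{xx}\pm\xi_{xi})|\le4\eps^2t$. If $t\le\eps/4$, then
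$\zeta\pm\zeta_i\ge\eps-2t-2\eps t\ge\eps/4$. All $m_i^\pm$ then vanish, and
\eqref{eq:m} holds.

Suppose $t>\eps/4$. Since $\zeta\ge0$, at most one of $\zeta\pm\zeta_i$ is
negative. Hence
\[
 \frac{m_i^++m_i^-}2
 \le16\eps\bigl[|\zeta_i|-\zeta\bigr]_++4\eps^2t
 \le16\eps\bigl[|\xi_{zi}|+|w|-\eps\bigr]_++O(\eps^2t).
\]
This gives $m_i^\pm=O(\eps t)$. Next, $\eps^2t\le4\eps t^2$, and
$4\eps[\alpha-\eps]_+\le\alpha^2$ for every real $\alpha$. Therefore
\[
 \frac14\cdot\frac{m_i^++m_i^-}2\le(|\xi_{zi}|+|w|)^2+O(\eps t^2)
 \le\tfrac32\xi_{zi}^2+3w^2+O(\eps t^2).
\]
Averaging over $i$ proves \eqref{eq:m}.

\subsection*{Step 4. The first-order term}

From the definitions,
\[
 \bar c=\sum_i\xi_{ii}+2\xi_{zz}+2\eps\xi_{xz},\qquad
 \bar d=(p+16\eps^2)\xi_{xx}+16\eps w+q\sum_i\xi_{ii}.
\]
We have the exact identity
\begin{equation}\label{eq:trace}
 \tr\xi=\Bigl(1-\eps-\frac p4\Bigr)a+\eps b
        +\Bigl(\frac12-2\eps\Bigr)\bar c+\frac14\bar d .
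\end{equation}
Indeed, the coefficients on the right are
\[
\begin{array}{ll}
 \xi_{xx}:& (1-\eps-p/4)+\eps(1-4\eps)+(p+16\eps^2)/4=1,\\
 \xi_{ii}:& (1/2-2\eps)+q/4=1,\\
 \xi_{zz}:& 4\eps+2(1/2-2\eps)=1,\\
 \xi_{xz}:& -\eps(1-4\eps)+2\eps(1/2-2\eps)=0,\\
 w:& -4\eps+4\eps=0 .
\end{array}
\]
Put $S=a+\bar c+(\bar d+\bar m)$. This is a sum of three nonnegative terms, and
$S=O(t)$. For small $\eps$ the coefficients of $a$ and $\bar c$ in
\eqref{eq:trace} are at least $1/4$. Hence
\begin{equation}\label{eq:first}
 \tr\xi\ge\frac S4+\eps b-\frac{\bar m}4 .
\end{equation}

\subsection*{Step 5. The second-order term}

Put $E=S+\eps t$, so that $E=O(t)$. By \eqref{eq:a}, \eqref{eq:c} and
\eqref{eq:d}, each of $a$, $c_i^\pm$ and $d_i^\pm+m_i^\pm$ lies in $[0,2kS]$. By
\eqref{eq:m}, each of $a,c_i^\pm,d_i^\pm$ is therefore $O(E)$. Looking in turn
at $a$, at $d_i^++d_i^-$ and at $c_i^++c_i^-$, we get
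\begin{equation}\label{eq:diag}
 \xi_{xx},\ \xi_{ii},\ \xi_{zz}=O(E).
\end{equation}
The differences $d_i^+-d_i^-$ and $c_i^+-c_i^-$, the definition \eqref{eq:b},
and \eqref{eq:ij} then give
\begin{equation}\label{eq:off}
\begin{aligned}
 \xi_{xi}&=-2k\,\xi_{ix}+O(E), &\qquad
 \xi_{iz}&=-\tfrac2k\,\xi_{zi}+O(E),\\
 \xi_{xz}&=-b-4w+O(E), &
 \xi_{ji}&=-\xi_{ij}+O(E+\eps^4)\quad(i<j).
\end{aligned}
\end{equation}
Since $\tr(\xi^2)=\sum_{\mu,\nu}\xi_{\mu\nu}\xi_{\nu\mu}$, it follows that
\begin{equation}\label{eq:second}
 -\frac12\tr(\xi^2)=bw+4w^2+\frac2k\sum_i\xi_{zi}^2+2k\sum_i\xi_{ix}^2
   +\sum_{i<j}\xi_{ij}^2+O(tE+t\eps^4).
\end{equation}
Define
\[
 Q=S+b\zeta+w^2+\sum_i\xi_{zi}^2+\sum_i\xi_{ix}^2+\sum_{i<j}\xi_{ij}^2 .
\]
Every term of $Q$ is nonnegative. Insert \eqref{eq:first}, \eqref{eq:m} and
\eqref{eq:second} into
\[
 \log\det(I+\xi)=\tr\xi-\tfrac12\tr(\xi^2)+O(t^3).
\]
The resulting coefficient of $w^2$ is $4-3=1$, and that of $\xi_{zi}^2$ is
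$\frac2k-\frac3{2k}=\frac1{2k}$. Also
$\eps b+bw=b\zeta-\eps ab=b\zeta+O(\eps t^2)$. We obtain
\begin{equation}\label{eq:logdet}
 \log\det(I+\xi)\ge\frac Q{4k}-O\bigl(tS+(\eps+t)t^2+t\eps^4\bigr).
\end{equation}

\subsection*{Step 6. Absorbing the errors}

It remains to bound $t$ in terms of $Q$. We first bound $b$. Adding
\eqref{eq:b} and \eqref{eq:bb} and using \eqref{eq:diag} gives
$0\le b\le b+b'=8\eps+O(E)$. Since $\xi_{xx}\ge0$, we also have
$\eps\le\zeta+|w|$. As $b=O(t)$,
\[
 b^2\le8b\zeta+8b|w|+O(tE)\le8b\zeta+\tfrac12b^2+32w^2+O(tE).
\]
Thus $b^2=O(Q+tE)$. By \eqref{eq:diag}, \eqref{eq:off} and $E^2=O(tE)$, the
square of every entry of $\xi$ is now $O(Q+tE+\eps^8)$. Since
$tE=tS+\eps t^2\le Q+\eps t^2$, for small $\eps$ this gives
\[
 t^2=O(Q+\eps^8).
\]
The error term in \eqref{eq:logdet} is therefore
$O\bigl((\eps+t)Q+\eps^4\sqrt Q+\eps^8\bigr)$. By Step~1, $\eps+t\to0$ as
$\eps\to0$. So there is $C=C(n)$ such that, for small $\eps$,
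\[
 \log\det(I+\xi)\ge\frac Q{8k}-C\eps^4\sqrt Q-C\eps^8\ge-(2kC^2+C)\,\eps^8 .
\]
Hence $\det\Lambda\ge2-O(\eps^8)$. This proves Proposition~\ref{prop:lower}, and
with it Theorem~\ref{thm:main}. \qed

\begin{thebibliography}{99}

\bibitem{BK} A.~Bezdek and W.~Kuperberg,
\emph{Dense packing of space with various convex solids}, arXiv:1008.2398.

\bibitem{Cassels} J.~W.~S. Cassels,
\emph{An Introduction to the Geometry of Numbers}, Springer, 1971.

\bibitem{CR} J.~H.~H. Chalk and C.~A. Rogers,
\emph{The critical determinant of a convex cylinder},
J. London Math. Soc. 23 (1948), 178--187.

\bibitem{CS} J.~H. Conway and N.~J.~A. Sloane,
\emph{Sphere Packings, Lattices and Groups}, 3rd ed., Springer, 1999.

\bibitem{FT} L.~Fejes T\'oth,
\emph{Some packing and covering theorems},
Acta Sci. Math. (Szeged) 12 (1950), 62--67.

\bibitem{Gargava} N.~P. Gargava,
\emph{On two counterexamples in the geometry of numbers}, arXiv:2607.11695.

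\bibitem{McMullen} P.~McMullen,
\emph{Convex bodies which tile space by translation},
Mathematika 27 (1980), 113--121.

\bibitem{Rogers} C.~A. Rogers,
\emph{The closest packing of convex two-dimensional domains},
Acta Math. 86 (1951), 309--321.

\bibitem{Woods} A.~C. Woods,
\emph{The critical determinant of a spherical cylinder},
J. London Math. Soc. 33 (1958), 357--368.

\bibitem{Yeh} Y.~Yeh,
\emph{Lattice points in a cylinder over a convex domain},
J. London Math. Soc. 23 (1948), 188--195.

\bibitem{Zong05} C.~Zong,
\emph{On the packing densities and the covering densities of the Cartesian
products of convex bodies}, Monatsh. Math. 145 (2005), 73--81.

\bibitem{Zong14} C.~Zong,
\emph{Functionals on the spaces of $n$-dimensional convex bodies},
arXiv:1402.3684.

\end{thebibliography}

\end{document}
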